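# Boundaries of one-dimensional Bers slices have Hausdorff dimension greater than one

Claude

*Autonomous unpublished manuscript*

**§0. Introduction.** If $Y$ is a hyperbolic Riemann surface of finite type, then the quasi-Fuchsian groups which uniformize $Y$ on one side form a bounded domain in a vector space of quadratic differentials. This domain is the *Bers slice* of $Y$, and it is biholomorphic to Teichmüller space [B]. For a once-punctured torus it lies in $\mathbb C$. Four-punctured spheres give the same domains, since both kinds of surface cover an orbifold of signature $(2,2,2,\infty)$. Pinching $Y$ gives another plane domain, the *Maskit slice*. Minsky [Mi] proved that all of these are Jordan domains in the sphere.

Computer pictures (see [KoS], [MSW]) have long suggested that the boundaries are fractal, which raises the question of whether their Hausdorff dimension exceeds 1. For limit sets and Julia sets, the corresponding theorems of Bowen [Bo] and Zdunik [Z] rest on a conformal dynamical system acting on the set. Here the natural dynamics, that of the mapping class group, carries one slice to another. We answer the question as follows.

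**Theorem.** *There is a $\delta>0$ with the following property. Let $\mathcal B\subset\mathbb C$ be a Bers slice of a once-punctured torus, or the Maskit slice. Then $\dim_H(U\cap\partial\mathcal B)\ge1+\delta$ for every open set $U$ which meets $\partial\mathcal B$.*

**Corollary.** *In the character variety of the once-punctured torus, which has real dimension 4, the boundary of quasi-Fuchsian space has Hausdorff dimension at least $3+\delta$.*

McMullen [Mc] showed that cusps are dense in Bers boundaries. Miyachi [My] showed that the slices above are not quasidisks, and Goodman [G] found a dense set of boundary points with infinite spiraling. As far as we know, no lower bound for the dimension beyond the trivial one had been proved. We do not determine the dimension, and we do not treat higher dimensional Teichmüller spaces.

Our starting point is the method of Bedford and Kim [BK] for Hénon maps, which Cantat and Dujardin [CD] developed further. In [BK], a smooth piece of Julia set is blown up to a straight line in an entire curve. Function theory in a half plane then determines the multipliers at the fixed points, and these violate an algebraic identity. We use cusps in place of fixed points, and the identity is Markov's. (For the analogy between the two settings, see [C].)

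The main new step is a growth estimate (Lemma 2.2), which shows that most blow-ups converge on all of $\mathbb C$. It was suggested by the normal families in [BS] and by the use of entire functions of small order in [DL]. The passage from non-flatness to dimension follows ideas of Jones [J] and Makarov [Ma].

**§1. Trace functions.** Let $\mathbb H$ be the upper half plane, with distance $d$ given by $|d\tau|/\Im\tau$, and let $\Delta(\tau,s)$ be the hyperbolic disk of radius $s$ about $\tau$. Unless another dependence is indicated, $c$ and $C$ denote positive absolute constants.

For a univalent map $\Phi:\mathbb H\to\mathbb C$ we set $\rho(\tau)=\Im\tau\,|\Phi'(\tau)|$. The Koebe theorems give a constant $c_1\in(0,1)$ such that
$$\tfrac12\rho(\tau)\le{\rm dist}(\Phi(\tau),\partial\Phi(\mathbb H))\le2\rho(\tau),\qquad \Big|\frac{\Phi''}{\Phi'}\Big|\le\frac3{\Im\tau},\qquad \Phi(\Delta(\tau,1))\supset\{|w-\Phi(\tau)|<c_1\rho(\tau)\}.\tag{1.1}$$
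If $d(\tau,\tau')$ is bounded, they also show that $\rho(\tau')$ is comparable to $\rho(\tau)$ and that $|\Phi(\tau')-\Phi(\tau)|=O(\rho(\tau))$.

The essential, non-peripheral simple closed curves on the punctured torus $X_\tau=(\mathbb C-(\mathbb Z+\tau\mathbb Z))/(\mathbb Z+\tau\mathbb Z)$ are indexed by slopes $r=p/q\in\mathbb Q\cup\{\infty\}$, written in lowest terms. The extremal length of $r$ is
$$E_\tau(r)=|q\tau-p|^2/\Im\tau .$$
We have $E_{g\tau}(gr)=E_\tau(r)$ for $g\in SL_2(\mathbb Z)$, and
$$E_\tau(r)\le e^{d(\tau,\tau')}E_{\tau'}(r).\tag{1.2}$$

We fix an exponent $\kappa\in(\frac12,1)$, whose value is given in Lemma 2.2. By a *slice* we mean a univalent map $\Phi:\mathbb H\to\mathbb C$, together with an entire function $t_r$ for each slope $r$, such that:

(i) If $r_1,r_2,r_3$ span a Farey triangle, then $t_{r_1}^2+t_{r_2}^2+t_{r_3}^2=t_{r_1}t_{r_2}t_{r_3}$.

(ii) No $t_r$ has a zero in $\Phi(\mathbb H)$.

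(iii) At $w=\Phi(\tau)$ we have $|t_r|\le2\exp\sqrt{2\pi E_\tau(r)}$ and $|t_r^2-4|\le4\sinh^2(\pi E_\tau(r))$.

(iv) For each $\tau$ there is a constant $A$ such that, for all $r$ and all $w\in\mathbb C$,
$$\log^+\frac{|t_r(w)|}2\le A\sqrt{E_\tau(r)}\,\Big(1+\frac{|w-\Phi(\tau)|}{\rho(\tau)}\Big)^\kappa .$$

We write $A(\tau)$ for the smallest such constant. By Koebe and (1.2), it changes by a bounded factor when $\tau$ moves a bounded distance.

An affine change of $w$ takes a slice to a slice and preserves $A$. For $g\in SL_2(\mathbb Z)$, the pair $(\Phi\circ g,(t_{gr})_r)$ is also a slice, and its functions $\rho$ and $A$ are $\rho\circ g$ and $A\circ g$.

**Lemma 1.1.** *Each domain $\mathcal B$ in the Theorem has the form $\Phi(\mathbb H)$ for a slice.*

*Proof.* Let $Y=X_\sigma$. In a suitable affine coordinate $w$, the Bers slice lies in the line of Lamé equations
$$v''+(\tfrac14\wp_\sigma(z)+w)v=0\tag{1.3}$$
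(see [KoS]). The monodromy matrices $P(w),Q(w)\in SL_2(\mathbb C)$ along the two periods are entire in $w$, and their commutator has trace $-2$. Gronwall's inequality, applied to the vector $((1+|w|)^{1/2}v,\,v')$, gives
$$\log\|P(w)\|,\ \log\|Q(w)\|\le C_\sigma(1+|w|)^{1/2}.$$
For the Maskit slice (see [KeS]) we take $P=\begin{pmatrix}iw&i\\ i&0\end{pmatrix}$ and $Q=\begin{pmatrix}1&2\\0&1\end{pmatrix}$, which have the same properties.

In both cases there is a biholomorphism $\Phi:\mathbb H\to\mathcal B$ with the following property. For $w=\Phi(\tau)$, the group $\langle P,Q\rangle$ is discrete and free, and it has an invariant, simply connected component $\Omega$ whose quotient is the marked surface $X_\tau$.

Let $t_r$ be the trace of a word representing $r$. Then (i) is the Fricke identity, and (ii) holds because there are no elliptic elements. The word may be taken of length $|p|+|q|\le C_\tau\sqrt{E_\tau(r)}$, and this gives (iv).

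Condition (iii) is Bers' inequality, whose proof we recall. It is trivial for a parabolic element. Otherwise, write the element as $\gamma(z)=e^Lz$ with $\Re L>0$, and let $\ell$ be the hyperbolic length of $r$ on $X_\tau$. The annulus $\Omega/\langle\gamma\rangle$ has modulus $\pi/\ell$ and embeds in the torus $\mathbb C/(2\pi i\mathbb Z+L\mathbb Z)$. We choose the branch of $L$ which represents its core curve. The length–area inequality gives $\pi/\ell\le2\pi\Re L/|L|^2$, so $|L|\le2\ell$.

Since $X_\tau$ has hyperbolic area $2\pi$, we have $\ell^2\le2\pi E_\tau(r)$. Since it contains an annulus of modulus $1/E_\tau(r)$ homotopic to $r$, we have $\ell\le\pi E_\tau(r)$. Now (iii) follows from $t_r=\pm2\cosh(L/2)$. ∎

**Lemma 1.2.** *There is no slice with $\Phi\in PSL_2(\mathbb R)$.*

*Proof.* Suppose there is one. Choose a Farey triangle whose vertices are finite and different from the pole of $\Phi$. Let $r=p/q$ be one of the vertices, and set $w_r=\Phi(r)\in\mathbb R$. Since $E_{r+iy}(r)=q^2y$, condition (iii) shows that $t_r^2-4$ vanishes to second order at $w_r$. Thus $t_r(w_r)=\pm2$ and $t_r'(w_r)=0$.

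By (iv), $t_r$ has order less than 1, so it is a product of genus zero over its zeros $z_j$. It follows that
$$0=\Im\frac{t_r'(w_r)}{t_r(w_r)}=\sum_j\frac{\Im z_j}{|w_r-z_j|^2}.$$
By (ii) we have $\Im z_j\le0$, so every $z_j$ is real. Since $t_r(w_r)$ is real, $t_r$ is real on $\mathbb R$.

This applies to all three vertices. Evaluating (i) at $w_{r_1}$, where $t_{r_1}=\pm2$, we obtain $(t_{r_2}\mp t_{r_3})^2=-4$. This is impossible for real numbers. ∎

We say that $\tau$ is *$\Lambda$-regular* if $A(\tau)\le\Lambda$ and $E_\tau(r)\ge1/\Lambda$ for all $r$. Such a point is moved by $SL_2(\mathbb Z)$ into the compact set
$$F_\Lambda=\{|\Re\tau|\le\tfrac12,\ \tfrac12\le\Im\tau\le\Lambda\}.$$

**Lemma 1.3.** *For each $\Lambda$ there is an $m(\Lambda)>0$ such that, at every $\Lambda$-regular point $\tau$ of every slice,*
$$\iint_{\Delta(\tau,1/10)}|\Phi''/\Phi'|^2\,dx\,dy\ge m(\Lambda).$$

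*Proof.* Suppose that the integrals tend to zero for a sequence of slices $(\Phi_j,t_{j,r})$ and $\Lambda$-regular points $\tau_j$. Set $h_j(\zeta)=\Re\tau_j+\zeta\,\Im\tau_j$. After an affine change of $w$, the map $\Phi_j\circ h_j$ has value $i$ and derivative 1 at $i$. These maps form a normal family, and every limit has vanishing second derivative. So they converge to the identity.

Choose $g_j\in SL_2(\mathbb Z)$ with $g_j^{-1}\tau_j\in F_\Lambda$. The maps $h_j^{-1}g_j$ are bounded in $PSL_2(\mathbb R)$. Along a subsequence, therefore, $\Phi_j\circ g_j$ converges to some $h\in PSL_2(\mathbb R)$. By (iv), we may also assume that for each $r$ the functions $t_{j,g_jr}$ converge locally uniformly on $\mathbb C$.

Conditions (i), (iii) and (iv) pass to the limit. By (iii), no limit function vanishes identically, so (ii) holds by Hurwitz's theorem. The limit is a slice with $\Phi=h$, contrary to Lemma 1.2. ∎

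**§2. Blowing up the boundary.** We now show that regular points are abundant. The first tool is the Carleman–Tsuji estimate.

**Theorem 2.1** ([T, Theorem III.67]). *Let $D\subset\mathbb C$ be open, and suppose that $D$ contains no circle $\{|w|=x\}$ with $2R_1\le x\le R_2/2$. Let $\theta(x)$ be the angular measure of $D\cap\{|w|=x\}$. If $w_0\in D$ and $|w_0|=R_1<R_2/4$, then the harmonic measure at $w_0$ of $\{|w|=R_2\}$ in $D\cap\{|w|<R_2\}$ is at most*
$$C\exp\Big(-\pi\int_{2R_1}^{R_2/2}\frac{dx}{x\,\theta(x)}\Big).$$

Along a geodesic of length $s$, (iii) allows $\log|t_r|$ to grow like $e^{s/2}$. At a typical boundary point the scale $\rho$ changes roughly like $e^s$, so this is growth of order $\frac12$. Order $\frac12$ is exactly the borderline case of the Phragmén–Lindelöf principle for the complement of a curve. We gain a margin by thickening the curve.

**Lemma 2.2.** *There are absolute constants $\kappa\in(\frac12,1)$ and $\eta>0$ for which the following holds in every slice. Let $\gamma:[0,T]\to\mathbb H$ be a unit speed geodesic from $\tau_1$ to $\tau_0$, with $T\ge1$. Suppose that for some $K\ge1$,*
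$$\rho(\gamma(s))\ge K^{-1}e^{(1-\eta)s}\rho(\tau_1)\quad(0\le s\le T),\qquad|\Phi(\tau_1)-\Phi(\tau_0)|\le K\rho(\tau_0).$$
*Then $A(\tau_1)\le C_K\,(1+e^{-\eta T}A(\tau_0))$.*

*Proof.* We normalize so that $\Phi(\tau_1)=0$ and $\rho(\tau_1)=1$. Assume $\eta\le\frac12$, and set
$$\kappa_0=\frac1{2(1-\eta)},\qquad R=e^{(1-\eta)T},\qquad R_*=c_1R/K.$$
Fix $r$, and consider the subharmonic function
$$v(w)=E_{\tau_1}(r)^{-1/2}\log^+(|t_r(w)|/2).$$
We have $\rho(\tau_0)\ge R/K$ and $e^{T/2}=R^{\kappa_0}$. So (iv) at $\tau_0$ and (1.2) give
$$v(w)\le C_KA(\tau_0)R^{\kappa_0}(1+|w|/R)^\kappa,\qquad w\in\mathbb C.\tag{2.1}$$

Let $\mathcal E$ be the image under $\Phi$ of the closed 1-neighborhood of $\gamma$. By the first estimate in (1.1), $\rho(\tau)\le C(1+|\Phi(\tau)|)$ for all $\tau$. Thus if $w=\Phi(\tau)$ and $d(\tau,\gamma(s))\le1$, our hypothesis gives
$$e^{(1-\eta)s}\le C_K(1+|w|).\tag{2.2}$$
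At such a point, (iii) and (1.2) give $v(w)\le Ce^{s/2}$. Hence
$$v(w)\le C_K(1+|w|)^{\kappa_0},\qquad w\in\mathcal E.\tag{2.3}$$

Next we estimate harmonic measure in $D=\mathbb C-\mathcal E$. By (1.1), the curve $\Phi\circ\gamma$ runs from 0 to a point of modulus at least $R_*$. For $2\le x\le R_*$, let $s(x)$ be the first time at which it has modulus $x$, and put $\lambda(x)=\rho(\gamma(s(x)))\le Cx$.

The set $\mathcal E$ contains a disk of radius $c_1\lambda(x)$ centered on $\{|w|=x\}$. So there is an absolute constant $a\in(0,1]$, independent of $\kappa$ and $\eta$, such that
$$\frac\pi{\theta(x)}\ \ge\ \frac12+a\,\frac{\lambda(x)}x\ \ge\ \frac{1+a}2-\frac a{16}\cdot\frac x{\lambda(x)}.$$
The second inequality is the inequality of arithmetic and geometric means.

Since $|(\Phi\circ\gamma)'|=\rho\circ\gamma$, a change of variables and (2.2) give
$$\int_2^X\frac{dx}{\lambda(x)}\le s(X)\le2\log X+C_K,\qquad 2\le X\le R_*.$$
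Let $w_0\in D$ have modulus $R_1\ge1$. By Theorem 2.1, the harmonic measure $\omega(R_2)$ at $w_0$ of the circle of radius $R_2$ satisfies
$$\omega(R_2)\le C_K\,(R_1/R_2)^{(1+a)/2}R_2^{a/8},\qquad R_1\le R_2\le R_*.\tag{2.4}$$
(For $R_2\le4R_1$ this is trivial.)

We now choose $\kappa=\frac12+\frac a4$ and $\eta=\frac a{32}$. Then
$$\kappa_0+\frac a8\le\kappa-\frac a{16},\qquad\kappa<\frac{1+a}2,\qquad R^{-a/16}\le e^{-\eta T}.$$

Suppose that $R_1<R_*$, and apply the maximum principle in $D\cap\{|w|<R_*\}$. The part of the boundary where $|w|\ge R_2$ has harmonic measure at most $\omega(R_2)$. We use (2.3) on $\mathcal E$ and (2.1) on the outer circle, and then (2.4), to obtain
$$\begin{aligned}v(w_0)&\le C_K\sum_{k\ge0,\ 2^kR_1\le R_*}(2^kR_1)^{\kappa_0}\,\omega(2^kR_1)+C_KA(\tau_0)R^{\kappa_0}\,\omega(R_*)\\&\le C_K\,\big(1+R^{-a/16}A(\tau_0)\big)\,R_1^\kappa .\end{aligned}$$
The same bound holds at points of $\mathcal E$ by (2.3), and at points with $|w|\ge R_*$ by (2.1). For $|w|\le1$ we apply the maximum principle once more. The constants do not depend on $r$, so the Lemma follows. ∎

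To verify the hypotheses of Lemma 2.2 we use the martingale associated with a Bloch function. Let $I=[-\frac12,\frac12]$.

**Theorem 2.3** ([Ma]). *Let $b$ be holomorphic on $\mathbb H$, with $b(i)=0$ and $|b'(\zeta)|\le3/\Im\zeta$. Then there is a dyadic martingale $(M_n)$ on $I$ such that $|M_n(\xi)-\Re b(\xi+i2^{-n})|\le C$ for all $\xi$ and $n$.*

Given a base point $\tau=x_0+iy_0$, we define for $\xi\in I$ and $t\ge0$
$$\tau(\xi,t)=x_0+y_0(\xi+ie^{-t}),\qquad u(\xi,t)=\log|\Phi'(\tau(\xi,t))/\Phi'(\tau)|.$$
Thus $\rho(\tau(\xi,t))=e^{u(\xi,t)-t}\rho(\tau)$. The function $u$ is 3-Lipschitz in $t$, and $|u(\xi,0)|\le C$.

The martingale in Theorem 2.3 has bounded increments, so Azuma's inequality gives
$$\Big|\int_Iu(\xi,t)\,d\xi\Big|\le C,\qquad\big|\{\xi\in I:|u(\xi,t)-u(\xi,s)|>x\}\big|\le C\exp\Big(\frac{-cx^2}{1+|t-s|}\Big).\tag{2.5}$$

From now on, "for $T$ large" means for $T\ge T_0$. The threshold $T_0$ may depend on the stated parameters and on an upper bound for $A(\tau)+y_0+1/y_0$, but not otherwise on the slice or on $\tau$.

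**Lemma 2.4.** *For each $\varepsilon\in(0,1)$ there is a $\Lambda=\Lambda(\varepsilon)$, independent of the slice and of $\tau$, with the following property. For $T$ large, and for $\xi$ outside a subset of $I$ of measure at most $\varepsilon$, the point $\tau'=\tau(\xi,T)$ is $\Lambda$-regular and satisfies*
$$|\Phi(\tau')-\Phi(\tau)|\le\Lambda\rho(\tau),\qquad\rho(\tau')\le\Lambda e^{-T/2}\rho(\tau).$$

*Proof.* We sum (2.5) over integer time steps and use the Lipschitz bound. This gives a $k=k(\varepsilon)$ such that, outside a set of measure $\varepsilon/2$,
$$u(\xi,T)-u(\xi,T-s)\le\eta s+k\quad\text{and}\quad u(\xi,s)\le\tfrac12s+k,\qquad0\le s\le T.$$
The second inequality says that $\rho(\tau(\xi,s))\le e^{k-s/2}\rho(\tau)$. Taking $s=T$, and also integrating in $s$, we obtain the two estimates in the statement.

Both hypotheses of Lemma 2.2 now hold for $\tau_1=\tau'$ and $\tau_0=\tau(\xi,0)$, with $K=Ce^k$. Since $A(\tau_0)\le CA(\tau)$, we get $A(\tau')\le2C_K$ for $T$ large.

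It remains to bound the extremal lengths from below. Put $y=y_0e^{-T}$ and $\epsilon_1=\varepsilon/6$. We may assume $y\le1$, so that $E_{\tau'}(\infty)\ge1$. If $E_{\tau'}(p/q)<\epsilon_1$, then
$$1\le q\le\sqrt{\epsilon_1/y}\qquad\text{and}\qquad|\Re\tau'-p/q|<\sqrt{\epsilon_1y}/q.$$
For each $q$, at most $qy_0+3$ values of $p$ can occur. Thus the corresponding values of $\xi$ have measure at most
$$\frac1{y_0}\sum_{q\le\sqrt{\epsilon_1/y}}(qy_0+3)\,\frac{2\sqrt{\epsilon_1y}}q\ \le\ 2\epsilon_1+\frac{C\sqrt y}{y_0}\Big(1+\log\frac1y\Big).$$
For $T$ large, this is less than $3\epsilon_1=\varepsilon/2$. ∎

**§3. Growth of length.** By Lemmas 1.3 and 2.4, a slice is far from flat at a definite proportion of the points on each scale. This forces $|\Phi'|$ to become large.

**Lemma 3.1.** *There is an absolute constant $c_2>0$ such that, for $T$ large, the set $\{\xi\in I:u(\xi,T)\ge c_2\sqrt T\}$ has measure at least $c_2$.*

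*Proof.* Set $b(\zeta)=\log\big(\Phi'(x_0+y_0\zeta)/\Phi'(\tau)\big)$. Choose a smooth function $0\le\chi\le1$, supported in $I$ and equal to 1 on $[-\frac25,\frac25]$, and define
$$V(y)=\int\chi(x)\,(\Re b(x+iy))^2\,dx.$$
The Laplacian of $(\Re b)^2$ is $2|b'|^2$, so
$$V''(y)=2\int\chi\,|b'|^2\,dx-\int\chi''\,(\Re b)^2\,dx.$$
For $x\in I$ and $y\le1$ we have $|b|\le C(1+\log\frac1y)$. Taylor's formula at $y=1$ therefore gives
$$V(e^{-T})\ge2\int_{e^{-T}}^1(y-e^{-T})\int\chi\,|b'|^2\,dx\,dy-C.\tag{3.1}$$

Let $\Lambda_0=\Lambda(\frac14)$, and let $n$ be a large integer. By Lemma 2.4, the point $\tau(\xi,n)$ is $\Lambda_0$-regular for a set of $\xi\in[-\frac14,\frac14]$ of measure at least $\frac14$. For these $\xi$, Lemma 1.3 says that the integral of $|b'|^2$ over $\Delta(\xi+ie^{-n},\frac1{10})$ is at least $m(\Lambda_0)$.

Each point lies in these disks for a set of $\xi$ of measure at most $Ce^{-n}$. Integrating over $\xi$, we find that the layer $|\log y+n|\le\frac1{10}$ contributes at least an absolute positive constant to (3.1), provided $n\le T-2$. Summing over $n$, we obtain
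$$\int_Iu(\xi,T)^2\,d\xi\ge V(e^{-T})\ge cT$$
for $T$ large.

By (2.5), we have $\int_Iu^4\le CT^2$ and $|\int_Iu|\le C$. Hölder's inequality now gives $\int_I|u|\ge c\sqrt T$, and so $\int_I\max(u,0)\ge c\sqrt T$ for $T$ large. Since $\int_Iu^2\le CT$, the Lemma follows from the Cauchy–Schwarz inequality. ∎

We fix $\Lambda=\Lambda(c_2/2)$ from now on. For $\tau\in\mathbb H$, let $D(\tau)$ be the closed disk with center $\Phi(\tau)$ and radius $2\Lambda\rho(\tau)$.

**Lemma 3.2.** *There is an absolute constant $T$ with the following property. If $\tau$ is a $\Lambda$-regular point of a slice, then there are a number $\alpha\in[e^{-T},\frac14]$ and $\Lambda$-regular points $\tau_1,\dots,\tau_N$, with $N\ge2/\alpha$, such that:*

(a) *$\alpha\rho(\tau)\le\rho(\tau_j)\le2\alpha\rho(\tau)$;*

(b) *the disks $D(\tau_j)$ lie in $D(\tau)$, at mutual distance at least $\Lambda\alpha\rho(\tau)$.*

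*Proof.* The statement is invariant under $SL_2(\mathbb Z)$, so we may assume that $\tau\in F_\Lambda$. Then "for $T$ large" refers to an absolute threshold.

By Lemmas 2.4 and 3.1, there is a set of $\xi$ of measure at least $c_2/2$ for which $\tau'=\tau(\xi,T)$ is $\Lambda$-regular, $|\Phi(\tau')-\Phi(\tau)|\le\Lambda\rho(\tau)$, and
$$e^{-T+c_2\sqrt T}\le\rho(\tau')/\rho(\tau)\le\Lambda e^{-T/2}.$$
On a subset of measure at least $c/T$, this ratio lies in a single interval $[\alpha,2\alpha]$, with $e^{-T+c_2\sqrt T}\le\alpha\le\frac14$. The subset contains at least $ce^T/T$ values of $\xi$ at mutual distance at least $4e^{-T}$.

The corresponding disks $\Delta(\tau',1)$ are disjoint. By (1.1), so are the Euclidean disks of radius $c_1\alpha\rho(\tau)$ about the points $\Phi(\tau')$. We may therefore keep a fixed proportion of these points so that they are at mutual distance at least $9\Lambda\alpha\rho(\tau)$.

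Now (a) and (b) hold, and $N\alpha\ge ce^{c_2\sqrt T}/T$. We fix $T$ large enough that this is at least 2. ∎

*Proof of the Theorem.* By Lemma 1.1, we may write $\mathcal B=\Phi(\mathbb H)$ for a slice. Take a point whose image is very close to a given point of $U\cap\partial\mathcal B$. By (1.1), $\rho$ is very small there. Applying Lemma 2.4 at this point, we find a $\Lambda$-regular point $\tau_*$ with $D(\tau_*)\subset U$.

Starting from $\tau_*$, we apply Lemma 3.2 repeatedly. This produces a tree of nested disks, which defines a Cantor set $\mathcal C\subset U$. Along each branch $\rho$ tends to zero, so $\mathcal C\subset\partial\mathcal B$ by (1.1).

Let $\nu$ be the probability measure on $\mathcal C$ which divides the mass of each disk equally among its children. Set $\delta=(\log2)/T$. Since $\alpha\ge e^{-T}$, we have
$$1/N\le\alpha/2\le\alpha^{1+\delta}\le(\rho(\tau_j)/\rho(\tau))^{1+\delta}.$$
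Thus $\nu(D(\tau))\le(\rho(\tau)/\rho(\tau_*))^{1+\delta}$ for every disk of the tree. In particular, $\nu$ has no atoms.

Now let $Z\subset\mathcal C$ be a Borel set with at least two points, and let $D(\tau)$ be the smallest disk of the tree which contains it. Then $Z$ meets two children of $D(\tau)$, so ${\rm diam}\,Z\ge\Lambda e^{-T}\rho(\tau)$ by (b). It follows that
$$\nu(Z)\le C\,({\rm diam}\,Z/\rho(\tau_*))^{1+\delta}.$$
By the mass distribution principle, $\dim_H\mathcal C\ge1+\delta$. ∎

*Proof of the Corollary.* Let $\mathcal B_\sigma$ be the Bers slice of $X_\sigma$ in the coordinate $w$ of (1.3), and set
$$S=\{(\sigma,w)\in\mathbb H\times\mathbb C:w\in\partial\mathcal B_\sigma\}.$$
For $s<1+\delta$, every fiber of the projection $S\to\mathbb H$ has infinite $s$-dimensional Hausdorff measure. Eilenberg's inequality [F, 2.10.25] bounds the upper integral of these measures by a constant times $\mathcal H^{s+2}(S)$. Thus $\dim_HS\ge3+\delta$.

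The monodromy of (1.3) defines a holomorphic map from $\mathbb H\times\mathbb C$ to the character variety. Its image contains quasi-Fuchsian space, which is open. So the map is an immersion outside a proper analytic subset, whose real dimension is at most 2. Hence the image of $S$ also has dimension at least $3+\delta$. Groups on the boundary of a Bers slice are limits of quasi-Fuchsian groups but are not themselves quasi-Fuchsian [B]. So the image of $S$ lies in the boundary of quasi-Fuchsian space. ∎
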